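\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,hyperref}
\title{On the stable Resolution Conjecture in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\makeatletter\let\c@equation\c@theorem\makeatother

\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\bfL}{{\mathbf L}}
\newcommand{\calc}{{\mathcal C}}
\newcommand{\lf}{\mathrm{lf}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sign}{\operatorname{sign}}
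\newcommand{\id}{\operatorname{id}}

\begin{document}

\begin{abstract}
We prove that Quinn's resolution obstruction is trivial for every $3$-dimensional ENR homology manifold. This is the $3$-dimensional part of the Dimension Conjecture of Bryant, Ferry, Mio and Weinberger. It follows that a space $X$ is a $3$-dimensional ENR homology manifold if and only if $X \times \IR^2$ is a topological $5$-manifold, and that in this case $X \times \IR$ has a resolution. The proof also gives a stable realization theorem for a class of $3$-dimensional Poincar\'e duality groups which are not assumed to be hyperbolic.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{The motivating conjectures by Cannon and by Bryant-Ferry-Mio-Weinberger}

We are concerned with two conjectures about homology manifolds of low dimension. They are taken from~\cite{Cannon} and from the end of~\cite{BFMW93}. The terminology and the known results are recalled in Sections~\ref{sec:hm} and~\ref{sec:quinn}.

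\begin{conjecture}[Resolution Conjecture in dimension three]\label{con:res}
Every $3$-dimensional ENR homology manifold is the image of a topological $3$-manifold under a proper cell-like map.
\end{conjecture}

\begin{conjecture}[Dimension Conjecture]\label{con:dim}
Quinn's resolution obstruction $\iota(X) \in 1 + 8\IZ$ takes values other than $1$ in dimension four, but not in dimension three.
\end{conjecture}

Ferry-L\"uck-Weinberger~\cite{FLW} showed that the classifying space of a hyperbolic $3$-dimensional Poincar\'e duality group has the homotopy type of a closed manifold after crossing with any closed manifold of dimension $\ge 2$. The decisive step is the computation of Quinn's obstruction. They read it off from the boundary of the group, which is a genuine $2$-sphere.

A general $3$-dimensional homology manifold has no such boundary, and it need not contain a single manifold point. We compute the obstruction nevertheless, and thereby prove the stable version of Conjecture~\ref{con:res}.

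\subsection{The main results}

Manifolds and homology manifolds have empty boundary unless we say otherwise. They need not be compact or orientable.

\begin{theorem}[Triviality of Quinn's obstruction]\label{the:main}
Let $X$ be a connected $3$-dimensional ENR homology manifold. Then $\iota(X) = 1$.
\end{theorem}

This proves the $3$-dimensional part of Conjecture~\ref{con:dim}. It also answers Quinn's question~\cite[Problem~8.3]{QuinnProblems} whether there are exotic $3$-dimensional homology manifolds, where we take exotic to mean $\iota \neq 1$. The corresponding statement is false in every dimension $\ge 6$, see~\cite{BFMW96}.

\begin{theorem}[Stable Resolution Conjecture]\label{the:stable}\
\begin{enumerate}
\item\label{the:stable:mfd} A space $X$ is a $3$-dimensional ENR homology manifold if and only if $X \times \IR^2$ is a topological $5$-manifold. In this case $X \times N$ is a topological manifold for every topological manifold $N$ of dimension $\ge 2$;
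\item\label{the:stable:res} If $X$ is a $3$-dimensional ENR homology manifold, then $X \times \IR$ has a resolution;
\item\label{the:stable:four} If $W$ is a connected $4$-dimensional ENR homology manifold with non-empty ENR boundary, then the interior of $W$ has a resolution.
\end{enumerate}
\end{theorem}

In particular, let $G$ be the fundamental group of a closed aspherical $3$-dimensional ENR homology manifold. Then $BG \times N$ is homotopy equivalent to a closed topological manifold for every closed manifold $N$ of dimension $\ge 2$. Neither hyperbolicity nor the Farrell-Jones Conjecture is needed for this.

The method also applies to some Poincar\'e duality groups which are not known to come from homology manifolds.

\begin{definition}[Surface-like]\label{def:sl}
A connected space $Y$ is \emph{surface-like} if $H_2(Y;\IQ)$ is one-dimensional, say with generator $\alpha$, and the alternating form $(x,y) \mapsto \langle x \cup y, \alpha\rangle$ on $H^1(Y;\IQ)$ has rank at least four. A group is surface-like if its classifying space is.
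\end{definition}

\begin{theorem}[Stable realization of Poincar\'e duality groups]\label{the:groups}
Let $G$ be a finitely presented $3$-dimensional Poincar\'e duality group which is a Farrell-Jones group in the sense of~\cite[Section~4]{FLW}. Suppose that the kernel of its orientation homomorphism contains a surface-like subgroup.

Then the total surgery obstruction $s(BG)$ of~\cite[Section~5]{FLW} vanishes. For every closed smooth, PL or topological manifold $N$ of dimension $\ge 2$, the product $BG \times N$ is simple homotopy equivalent to a closed manifold of the same category.
\end{theorem}

The subgroup need not be finitely generated, see Example~\ref{exa:milnor}.

We do not prove Conjecture~\ref{con:res} itself. Nor do we decide the $4$-dimensional part of Conjecture~\ref{con:dim}.

\subsection{The method and its sources}

Removing a graph from a suitable small open subset of $X$ yields a surface-like space $Y$. If $Y$ were a manifold, the Loop Theorem would provide an incompressible surface of genus $\ge 2$ in $Y$. In a homology manifold we have neither transversality nor a Loop Theorem, and we know of no finiteness property of $\pi_1(Y)$.

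The main observation is that one can divide $\pi_1(Y)$ by its largest rationally perfect subgroup. The associated covering of $Y$ turns out to be rationally acyclic, and its deck group $\Lambda$ is locally indicable. Hence $\IQ\Lambda$ embeds in a division ring, and a dimension count replaces the Loop Theorem. We obtain a covering of $Y$ which has the homology of a closed surface $S$ for all rational local systems on $S$. A twisted signature of this covering can then be computed globally, where it is that of $S$, and locally, where it is multiplied by Quinn's obstruction.

Each step has predecessors.
\begin{itemize}
\item Acyclic coverings associated to perfect subgroups go back to Adams' work on $2$-complexes~\cite{Adams}; we use the results of Howie-Schneebeli~\cite{HS}.
\item The dimension count in Lemma~\ref{lem:FP} is the argument by which Jaikin-Zapirain and Linton~\cite{JL} prove homological coherence.
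\item Kapovich-Kleiner~\cite{KK} found peripheral surface subgroups in one-ended $2$-dimensional groups of type $\mathrm{FP}_2$ acting on coarse Poincar\'e duality spaces of dimension three. Lemmas~\ref{lem:ends} and~\ref{lem:full} are a rational version of their result, for which we give a direct proof.
\item Incompressible surfaces in a small open set with second homology of rank one are central to Pardon's work on the Hilbert-Smith Conjecture~\cite{Pardon}.
\item Lemma~\ref{lem:novikov} is Novikov's signature formula~\cite{Novikov}. Flat symplectic bundles over surfaces were used by Gromov~\cite{Gromov} to reprove the topological invariance of rational Pontrjagin classes.
\end{itemize}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Short review of ENR homology manifolds}\label{sec:hm}

An \emph{$n$-dimensional ENR homology manifold}, or generalized $n$-manifold, is a Euclidean neighborhood retract $X$ with $H_*(X,X \setminus \{x\};\IZ) \cong H_*(\IR^n,\IR^n \setminus \{0\};\IZ)$ for all $x \in X$. For the version with boundary see~\cite[Definition~6.3]{FLW}. A \emph{resolution} of $X$ is a proper cell-like surjection from a topological $n$-manifold onto $X$.

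\subsection{The status of the conjectures}

ENR homology manifolds of dimension $\le 2$ are manifolds. Conjecture~\ref{con:res} implies the Poincar\'e Conjecture. Given the latter, it is known under restrictions on the singular set or under general position hypotheses, see Thickstun~\cite{Thickstun}, Daverman-Thickstun~\cite{DT} and the survey~\cite{CRT}. Theorem~\ref{the:main} needs no such hypothesis, and its proof does not use the Poincar\'e Conjecture.

Cannon's other conjecture, about hyperbolic groups with boundary $S^2$, is the subject of~\cite{FLW}. A proof of it has been announced in~\cite{OpenAI}. It plays no role here.

\subsection{Duality}

From now on homology and cohomology have rational coefficients unless others are displayed.

Open subsets and connected coverings of ENR homology manifolds are again ENR homology manifolds, and the orientation sheaf is locally constant. Let $Y$ be an oriented $3$-dimensional ENR homology manifold. For every local system $A$, the cap product with the locally finite fundamental class $[Y] \in H_3^{\lf}(Y;\IZ)$ gives isomorphisms
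\begin{equation}\label{duality}
H^p_c(Y;A) \xrightarrow{\cong} H_{3-p}(Y;A), \qquad
H^p(Y;A) \xrightarrow{\cong} H^{\lf}_{3-p}(Y;A).
\end{equation}
For compact $Z \subseteq Y$ it gives isomorphisms
\begin{equation}\label{alexander}
\check{H}^p(Z) \xrightarrow{\cong} H_{3-p}(Y,Y \setminus Z).
\end{equation}
See~\cite[Chapter~V]{Bredon}. Sections~\ref{sec:acyclic} to~\ref{sec:surface} use only~\eqref{duality}, so we give it a name.

\begin{definition}[Duality space]
A \emph{duality space} is a connected ENR $Y$ with a class $[Y] \in H_3^{\lf}(Y;\IZ)$ such that the maps~\eqref{duality} are bijective for every connected covering of $Y$, equipped with the lifted class, and every local system on it.
\end{definition}

\begin{example}\label{exa:duality}
The following are duality spaces:
\begin{enumerate}
\item connected oriented $3$-dimensional ENR homology manifolds;
\item connected oriented coverings of finite $3$-dimensional simplicial Poincar\'e complexes. Here~\eqref{duality} is Poincar\'e duality on the base with induced and coinduced coefficients.
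\end{enumerate}
\end{example}

\begin{remark}[Lifting classes]\label{rem:lift}
Let $p \colon Y' \to Y$ be a covering of duality spaces which maps the open set $U' \subseteq Y'$ homeomorphically onto $U \subseteq Y$. A class in $H^1_c(U) = H^1_c(U')$ can be extended by zero to $Y$ and to $Y'$. The map $p_*$ sends the dual of the second extension to the dual of the first, since the two fundamental classes agree on $U' \cong U$.
\end{remark}

\section{Short review of Quinn's obstruction}\label{sec:quinn}

The next theorem is due to Quinn~\cite{QuinnEnds,Quinn83,Quinn87}, and its last assertion also uses Edwards' theorem, see~\cite{DavermanBook}. We write DDP for the disjoint disks property.

\begin{theorem}[Quinn's obstruction]\label{the:quinn}
Every connected ENR homology manifold $X$ has an invariant $\iota(X) \in 1 + 8\IZ$ satisfying:
\begin{enumerate}
\item\label{the:quinn:local} $\iota(U) = \iota(X)$ for every connected non-empty open $U \subseteq X$;
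\item\label{the:quinn:product} $\iota(X \times \IR^k) = \iota(X)$;
\item\label{the:quinn:res} if $\dim X \ge 4$, then $X$ has a resolution if and only if $\iota(X) = 1$;
\item\label{the:quinn:mfd} if $\dim X \ge 5$, then $X$ is a manifold if and only if $\iota(X) = 1$ and $X$ has the DDP.
\end{enumerate}
\end{theorem}

We also need the description of $\iota$ as a surgery obstruction. Let $\bfL$ be the $4$-periodic quadratic $L$-spectrum of $\IZ$. For $Y$ as in Example~\ref{exa:duality} the Atiyah-Hirzebruch spectral sequence has an edge homomorphism
\[
q \colon H_3^{\lf}(Y;\bfL) \to H_3^{\lf}(Y;L_0(\IZ)) = \IZ.
\]

Let $S$ be a closed oriented aspherical surface with fundamental group $\pi$. Since $\pi$ is a torsion free Farrell-Jones group, the decorations of the $L$-groups below do not matter. Denote by $\calc_{\IR}(\IZ\pi)$ the category of locally finitely generated free $\IZ\pi$-modules graded by $\IR$, with bounded morphisms. Splitting Poincar\'e complexes over $0 \in \IR$ gives the right vertical isomorphism in the following commutative square of assembly maps, see~\cite[\S 14]{RanickiLower} and~\cite[Appendix~C]{RanickiBook}:
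\begin{equation}\label{square}
\begin{array}{ccc}
H_3^{\lf}(S \times \IR;\bfL) & \longrightarrow & L_3(\calc_{\IR}(\IZ\pi)) \\
\downarrow{\scriptstyle\cong} & & \downarrow{\scriptstyle\cong} \\
H_2(S;\bfL) & \longrightarrow & L_2(\IZ\pi).
\end{array}
\end{equation}

Let $(\rho,h) \colon Y \to S \times \IR$ be a proper map. If $Y$ is a covering of a finite complex, we always require $h$ to be Lipschitz for the simplicial metric. A proper normal map $f \colon M \to Y$ of degree one then has a \emph{bounded surgery obstruction} $\sigma(f) \in L_3(\calc_{\IR}(\IZ\pi))$. It is the class of the quadratic kernel of $f$, with coefficients given by $\rho$ and grading given by $h$.

\begin{theorem}[Quinn's obstruction as a controlled surgery obstruction]\label{the:controlled}
Let $Y$ be a connected oriented $3$-dimensional ENR homology manifold and let $f \colon M \to Y$ be a proper normal map of degree one. Its controlled surgery obstruction $\theta(f) \in H_3^{\lf}(Y;\bfL)$ satisfies:
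\begin{enumerate}
\item $\iota(Y) = 1 \pm 8 \cdot q(\theta(f))$, where the sign depends only on conventions;
\item for every proper map $(\rho,h) \colon Y \to S \times \IR$, the assembly of $(\rho,h)_*\theta(f)$ is $\sigma(f)$.
\end{enumerate}
\end{theorem}

The first assertion is the definition of $\iota$, and the second says that relaxing control is assembly. See~\cite{Quinn83,Quinn87,FP,PQR},~\cite[\S 25 and Appendix~C]{RanickiBook} and~\cite[Section~1]{HR}. These obstructions are algebraic and are defined in every dimension. Alternatively one may cross everything with $\mathbb{CP}^2$.

\begin{remark}[Normal maps exist locally]\label{rem:normal}
Let $O$ be a connected open subset of an ENR homology manifold $X$ whose inclusion is nullhomotopic. Then $O$ is orientable and its Spivak fibration is trivial. So the Pontrjagin-Thom construction gives a proper normal map of degree one with target $O$. It can be restricted to open subsets and lifted to coverings.

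These are the only normal maps to homology manifolds which we use. In particular we need neither the global bundle reduction claimed in~\cite{FP} nor the realization theorem of~\cite{BFMW96}, whose original statements are shown in~\cite{HLWW} to be incompatible.
\end{remark}

\section{The existence of surface-like open subsets}

\begin{theorem}[Surface-like open subsets]\label{the:open}
Every connected non-compact oriented $3$-dimensional ENR homology manifold $O$ contains a surface-like open subset.
\end{theorem}

\begin{proof}
We first find a graph in $O$. By~\eqref{alexander}, no point and no embedded finite graph separates a connected open subset of $O$. Connected open subsets are arcwise connected. So in any of them we can choose an arc, and then a second arc with the same endpoints which misses an interior point of the first. The union of the two contains a circle. Hence $O$ contains two disjoint circles. Joining them by an arc, we obtain an embedded connected finite graph $\Gamma \subseteq O$ with $\dim H^1(\Gamma) = 2$.

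Next we construct a connected non-compact open neighborhood $V$ of $\Gamma$ which retracts to $\Gamma$ and satisfies $H_2(V) = 0$. Since $\Gamma$ and $O$ are ENRs, there is a relatively compact open neighborhood $V_1$ of $\Gamma$ with a retraction $r \colon V_1 \to \Gamma$ which is homotopic in $O$ to the inclusion. So $H_2(V_1) \to H_2(O)$ is zero.

The frontier of $V_1$ is a compact subset of the connected ENR $O \setminus \Gamma$. Hence it lies in a compact connected subset $C \subseteq O \setminus \Gamma$. Put $F = (O \setminus V_1) \cup C$. This set is closed and not compact. It is connected, because an open and closed subset of $F$ which misses $C$ is open and closed in $O$. Hence $H^0_c(F) = 0$, and $H^1_c(O \setminus F) \to H^1_c(O)$ is injective. Under~\eqref{duality} this is the map $H_2(O \setminus F) \to H_2(O)$, which factors through $H_2(V_1)$ and is therefore zero. We conclude $H_2(O \setminus F) = 0$. Let $V$ be the component of $O \setminus F$ containing $\Gamma$.

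Put $Y = V \setminus \Gamma$, which is connected. We have $H_2(V) = 0$ and $H_3(V) \cong H^0_c(V) = 0$. The homology sequence of $(V,Y)$ and~\eqref{alexander} yield an isomorphism and an injection
\[
H^0(\Gamma) \cong H_3(V,Y) \xrightarrow{\ \partial\ } H_2(Y), \qquad
H^1(\Gamma) \cong H_2(V,Y) \xrightarrow{\ \partial\ } H_1(Y).
\]
So $H_2(Y)$ is one-dimensional with generator $\alpha = \partial\mu$, where $\mu \in H_3(V,Y)$ comes from the fundamental class. For $0 \neq a \in H^1(\Gamma)$ we get
\[
r^*a \cap \alpha = \pm\, \partial(r^*a \cap \mu) \neq 0.
\]
Thus $r^*H^1(\Gamma) \subseteq H^1(Y)$ is a plane which meets the radical of the cup product form trivially. It is isotropic because $H^2(\Gamma) = 0$. Hence the form has rank at least four.
\end{proof}

\section{An acyclic covering with locally indicable deck group}\label{sec:acyclic}

A group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\IZ$. Such a group is torsion free. We use the following two results.

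\begin{theorem}[Locally indicable groups]\label{the:li}
Let $\Lambda$ be a countable locally indicable group.
\begin{enumerate}
\item\label{the:li:inj} \textup{(Howie-Schneebeli~\cite{HS})} A homomorphism $\varphi$ of projective $\IQ\Lambda$-modules is injective if $\IQ \otimes_{\IQ\Lambda} \varphi$ is injective;
\item\label{the:li:div} \textup{(Jaikin-Zapirain and L\'opez-\'Alvarez~\cite{JLA})} The ring $\IQ\Lambda$ embeds in a division ring.
\end{enumerate}
\end{theorem}

Call a group $P$ \emph{rationally perfect} if $H_1(P) = 0$.

\begin{lemma}\label{lem:radical}
Every group has a largest rationally perfect subgroup. It is normal, and the quotient is locally indicable.
\end{lemma}

\begin{proof}
Let $P$ be generated by all rationally perfect subgroups. It is normal. Every homomorphism $P \to \IQ$ vanishes on the generating subgroups, so $P$ is rationally perfect. Let $K$ be a finitely generated subgroup of the quotient which does not map onto $\IZ$. Then $K$ is rationally perfect. So is its preimage, which is an extension of $K$ by $P$. Hence the preimage is $P$, and $K$ is trivial.
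\end{proof}

Until the end of Section~\ref{sec:surface} let $Y$ be a surface-like duality space, and let $\alpha$ generate $H_2(Y)$. It is not compact, since otherwise $H^1(Y) \cong H_2(Y)$ would be one-dimensional. Let $P$ be the largest rationally perfect subgroup of the countable group $\pi_1(Y)$. Let $\widehat{Y} \to Y$ be the associated covering and let $\Lambda = \pi_1(Y)/P$ be its deck group.

\begin{theorem}[Acyclicity]\label{the:acyclic}
The space $\widehat{Y}$ has the rational homology of a point, and the cohomological dimension of $\Lambda$ over $\IQ$ is at most two.
\end{theorem}

\begin{proof}
Since $Y$ is connected and not compact, $H_0^{\lf}(Y;A) = 0$ for all local systems $A$. So $H^p(Y;A) = 0$ for $p \ge 3$ by~\eqref{duality}. Hence the rational singular chain complex of $\widehat{Y}$ is homotopy equivalent to a complex $C_2 \to C_1 \to C_0$ of projective $\IQ\Lambda$-modules. We have $H_1(\widehat{Y}) = H_1(P) = 0$. It remains to show that $\partial \colon C_2 \to C_1$ is injective.

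Choose $a \in H^1(Y)$ with $a \cap \alpha \neq 0$. It defines a non-trivial homomorphism $\Lambda \to \IQ$. Denote its kernel by $\Lambda_0$ and put $\Theta = \Lambda/\Lambda_0$. The complex $C' = \IQ \otimes_{\IQ\Lambda_0} C$ of projective $\IQ\Theta$-modules computes the homology of $\widehat{Y}/\Lambda_0$. By Theorem~\ref{the:li}~\eqref{the:li:inj} applied to $\Lambda_0$, it suffices to show that $C'_2$ contains no non-zero cycle.

Suppose that $z$ is one. Write $C'_2$ as a direct summand of a free $\IQ\Theta$-module. Since $\Theta$ is locally cyclic, the coordinates of $z$ lie in $\IQ[t,t^{-1}]$ for some non-trivial $t \in \Theta$. So $z = (t-1)^k z'$ for an element $z'$ of the free module which has a coordinate with non-zero augmentation. Multiplication by $t-1$ is injective on projective $\IQ\Theta$-modules. Hence $z'$ lies in $C'_2$ and is a cycle. Its image in $\IQ \otimes_{\IQ\Theta} C'_2$ is a non-zero cycle of top degree, so it represents a non-zero multiple of $\alpha$. Thus $\alpha$ comes from $H_2(\widehat{Y}/\Lambda_0)$. The pullback of $a$ to $\widehat{Y}/\Lambda_0$ vanishes, and we get the contradiction $a \cap \alpha = 0$.
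\end{proof}

\section{The ends of the intermediate coverings}\label{sec:ends}

For a subgroup $K \subseteq \Lambda$ put $Y_K = \widehat{Y}/K$. By Theorem~\ref{the:acyclic} we have for every $\IQ K$-module $A$
\begin{equation}\label{groupcoh}
H_*(Y_K;A) = H_*(K;A), \qquad H^*(Y_K;A) = H^*(K;A).
\end{equation}

Choose an exhaustion of $Y_K$ by compact sets, each contained in the interior of the next, whose complements $U_1 \supseteq U_2 \supseteq \cdots$ have finitely many components, none of them relatively compact. Let $\widehat{U}_n$ be the preimage of $U_n$ in $\widehat{Y}$. The modules $E_n = \IQ[\pi_0(\widehat{U}_n)]$ are finitely generated permutation modules over $\IQ K$. The maps $p_{n,m} \colon E_n \to E_m$ for $n \ge m$ are surjective. Put
\[
\Phi(A) = \colim_n H^0(U_n;A) = \colim_n \Hom_{\IQ K}(E_n,A).
\]
The structure maps of this direct system are injective.

We have $\colim_n H^1(Y_K,U_n;A) = H^1_c(Y_K;A) \cong H_2(K;A)$. So the cohomology sequences of the pairs $(Y_K,U_n)$ give an exact sequence, natural in $A$,
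\begin{equation}\label{endseq}
0 \to A^K \to \Phi(A) \to H_2(K;A) \to H^1(K;A) \to \colim_n H^1(U_n;A).
\end{equation}

\begin{lemma}[Finiteness]\label{lem:FP}
If $K \subseteq \Lambda$ is finitely generated, then $\IQ$ has a resolution of length two by finitely generated projective $\IQ K$-modules.
\end{lemma}

\begin{proof}
We may assume that $K$ is non-trivial, hence infinite. Then $(\IQ K)^K$ and $H_2(K;\IQ K)$ vanish, so $\Phi(\IQ K) = 0$ by~\eqref{endseq}. Therefore no $\pi_0(\widehat{U}_n)$ contains a free $K$-orbit.

Embed $\IQ K$ in a division ring $D$, using Theorem~\ref{the:li}~\eqref{the:li:div}. For $1 \neq g \in K$ the element $g-1$ is invertible in $D$, so $g$ fixes only $0 \in D$. We conclude $\Phi(D) = 0$. By~\eqref{endseq} the $D$-vector space $H_2(K;D)$ embeds in $H^1(K;D)$. The latter is finite-dimensional because $K$ is finitely generated.

By Theorem~\ref{the:acyclic} there is an exact sequence of right modules
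\[
0 \to P_2 \to (\IQ K)^k \to \IQ K \to \IQ \to 0
\]
with $P_2$ projective. The kernel of $P_2 \otimes_{\IQ K} D \to D^k$ is $H_2(K;D)$. Hence $P_2 \otimes_{\IQ K} D$ is spanned by finitely many elements of $P_2$. Write $P_2$ as a direct summand of a free module $F$. These elements lie in a submodule $F_0 \subseteq F$ spanned by finitely many basis vectors. Inside $F \otimes_{\IQ K} D$ we get
\[
P_2 \subseteq F \cap (F_0 \otimes_{\IQ K} D) = F_0.
\]
So the retraction $F \to P_2$ maps $F_0$ onto $P_2$, and $P_2$ is finitely generated.
\end{proof}

\begin{lemma}[Stability]\label{lem:ends}
Let $K \subseteq \Lambda$ be finitely generated. For large $n$ the map $\pi_0(\widehat{U}_{n+1}) \to \pi_0(\widehat{U}_n)$ is bijective, and the isotropy groups of the $K$-set $\pi_0(\widehat{U}_n)$ are finitely generated.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:FP} the homology and the cohomology of $K$ commute with products and with directed colimits of coefficient modules. By~\eqref{endseq} and the five lemma the same holds for $\Phi$.

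The identity maps of the modules $E_n$ define an element of $\prod_n \Phi(E_n) \cong \Phi(\prod_n E_n)$. It is represented by a homomorphism $E_m \to \prod_n E_n$ for a single $m$. Denote its components by $s_n \colon E_m \to E_n$. Then $s_n$ and $\id_{E_n}$ have the same class in $\Phi(E_n)$. Since the structure maps are injective, we get $s_n \circ p_{n,m} = \id_{E_n}$ for $n \ge m$. So the surjection $p_{n,m}$ is bijective, which proves the first claim.

Now $\Phi = \Hom_{\IQ K}(E_m,-)$ commutes with directed colimits, so $E_m$ is finitely presented. The same is then true for each of its summands $\IQ[K/J]$. Hence the left ideal generated by $\{g-1 \mid g \in J\}$ is generated by finitely many of these elements. The corresponding elements $g$ generate a subgroup $J_0 \subseteq J$ for which $\IQ[K/J_0] \to \IQ[K/J]$ is bijective. So $J_0 = J$.
\end{proof}

Let $K$ be finitely generated. By Lemma~\ref{lem:ends} the space $Y_K$ has finitely many ends $e$. For large $n$ they correspond to the components $U_{n,e}$ of $U_n$. The image $K_e$ of $\pi_1(U_{n,e})$ in $K$ is finitely generated and, up to conjugation, independent of large $n$. We call $K_e$ the \emph{group of the end}, and we call the end \emph{full} if $K_e = K$. We have
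\begin{equation}\label{Phi}
\Phi(A) = \bigoplus_e A^{K_e}.
\end{equation}

The \emph{class of the end} is the image $[e] \in H_2(Y_K)$ of the corresponding basis vector of $\Phi(\IQ)$. By~\eqref{endseq} the classes $[e]$ span the kernel of $H_2(K) \to H^1(K)$, and their sum is zero. We call $e$ \emph{essential} if the image of $[e]$ in $H_2(Y)$ is not zero.

\begin{lemma}[Lifting an end]\label{lem:lift}
Let $K \subseteq \Lambda$ be finitely generated and let $e$ be an essential end of $Y_K$ with group $J$. Then $Y_J$ has an end which is full and essential.
\end{lemma}

\begin{proof}
Let $n$ be large and let $\widehat{U}$ be a component of $\widehat{U}_n$ over $U_{n,e}$ with isotropy group $J$. Then $\widehat{U}/J \subseteq Y_J$ is a component of the preimage of $U_{n,e}$, and it maps homeomorphically onto $U_{n,e}$. The closure of $U_{n+1,e}$ lies in $U_{n,e}$. Its lift to $\widehat{U}/J$ is therefore closed in $Y_J$ and has compact frontier. It determines an end $e'$ of $Y_J$ whose small neighborhoods map homeomorphically onto those of $e$. So the group of $e'$ is $J$, and $[e']$ maps to $[e]$ by Remark~\ref{rem:lift}.
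\end{proof}

\begin{lemma}[Existence of an essential end]\label{lem:essential}
There is a finitely generated subgroup $K \subseteq \Lambda$ such that $Y_K$ has an essential end.
\end{lemma}

\begin{proof}
After scaling $\alpha$, its dual in $H^1_c(Y)$ is represented by a map $u \colon Y \to S^1$ which is equal to $1$ outside a compact set. The compact set $u^{-1}(-1)$ meets only finitely many components $W_j$ of the open set $u^{-1}(S^1 \setminus \{1\})$. Denote the intersections by $Z_j$; they are compact. The pullback of a generator of $H^1(S^1,S^1 \setminus \{-1\})$ is a sum of classes
\[
c_j \in H^1(Y,Y \setminus Z_j) = H^1(W_j,W_j \setminus Z_j).
\]
Each $c_j$ maps to zero in $H^1(W_j)$, since $u|_{W_j}$ omits the value $1$. Fix $j$ such that $c_j$ has non-zero image in $H^1_c(Y)$.

Choose a connected relatively compact open set $\Omega \subseteq \widehat{Y}$ whose image $B \subseteq Y$ satisfies $Z_j \subseteq B \subseteq W_j$. Let $K$ be generated by the finitely many $g \in \Lambda$ with $g\Omega \cap \Omega \neq \emptyset$. Then $K\Omega$ is a component of the preimage of $B$, and its isotropy group is $K$. Hence $B' = K\Omega/K \subseteq Y_K$ maps homeomorphically onto $B$, and $\pi_1(B') \to K$ is surjective.

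Lift $c_j$ to $B'$ and extend it by zero to a class $c' \in H^1_c(Y_K)$. The image of $c'$ in $H^1(Y_K) = \Hom(K,\IQ)$ restricts to zero on $B'$, so it vanishes. Hence the dual of $c'$ is a linear combination of classes of ends. Its image in $H_2(Y)$ is not zero by Remark~\ref{rem:lift}. So some end is essential.
\end{proof}

\section{Recognizing a surface group}\label{sec:surface}

Call a finitely generated group $K$ \emph{one-ended} if $H^0(K;\IQ K) = H^1(K;\IQ K) = 0$.

\begin{lemma}[Coverings with a full end]\label{lem:full}
Let $K \subseteq \Lambda$ be finitely generated. Suppose that $Y_K$ has a full end, and let $K_1, \ldots, K_m$ be the groups of the remaining ends.
\begin{enumerate}
\item\label{lem:full:others} Each $K_j$ is one-ended;
\item\label{lem:full:PD} If $K$ is one-ended, then $m = 1$ and $H^2(K;\IQ K) \cong \IQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $n$ the fundamental group of some component of $U_n$ maps onto $K$. So the last map in~\eqref{endseq} is injective, and $H_2(K;A) \cong \Phi(A)/A^K$. The full end contributes the summand $A^K$ to~\eqref{Phi}. We obtain a natural isomorphism
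\[
H_2(K;A) \cong \bigoplus_{j=1}^m A^{K_j}.
\]

Let $P_2 \to P_1 \to P_0$ be a resolution as in Lemma~\ref{lem:FP}. Put $P_i^* = \Hom_{\IQ K}(P_i,\IQ K)$ and let $\Delta = H^2(K;\IQ K)$ be the cokernel of $P_1^* \to P_2^*$. Then $\Hom_{\IQ K}(\Delta,A)$ is the kernel of $P_2 \otimes_{\IQ K} A \to P_1 \otimes_{\IQ K} A$, which is $H_2(K;A)$. The Yoneda Lemma gives
\begin{equation}\label{Delta}
\Delta \cong \bigoplus_{j=1}^m \IQ[K/K_j].
\end{equation}
Lemma~\ref{lem:FP} applies to each $K_j$, so its cohomology commutes with direct sums. Shapiro's Lemma now yields isomorphisms of vector spaces
\begin{equation}\label{Ext}
\Ext^i_{\IQ K}(\Delta,\IQ K) \cong \bigoplus_{j=1}^m H^i(K_j;\IQ K)
\cong \bigoplus_{j=1}^m \; \bigoplus_{K/K_j} H^i(K_j;\IQ K_j).
\end{equation}

\eqref{lem:full:others} For $i = 0$ the left side of~\eqref{Ext} is $H_2(K;\IQ K) = 0$. For $i = 1$ it is the cokernel of $P_2 \to \Hom_{\IQ K}(I,\IQ K)$, where $I$ is the image of $P_1^* \to P_2^*$. A homomorphism $I \to \IQ K$ defines an element of $P_1^{**} = P_1$ which annihilates the image of $P_0^*$. This element is a cycle, so it comes from $P_2$. Hence the left side vanishes for $i = 1$ as well.

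\eqref{lem:full:PD} If $K$ is one-ended, then $P_0^* \to P_1^* \to P_2^*$ is a projective resolution of $\Delta$. So $\Ext^2_{\IQ K}(\Delta,\IQ K)$ is the cokernel of $P_1 \to P_0$, which is $\IQ$. By~\eqref{Ext} we get
\[
\sum_{j=1}^m \, [K:K_j] \cdot \dim_{\IQ} H^2(K_j;\IQ K_j) = 1.
\]
No $H^2(K_j;\IQ K_j)$ is zero. Otherwise, by assertion~\eqref{lem:full:others}, the dual of a resolution for $K_j$ as in Lemma~\ref{lem:FP} would be contractible. Then so would be its double dual, whose zeroth homology is $\IQ$. We conclude $m = 1$ and $K_1 = K$, and~\eqref{Delta} shows $\Delta \cong \IQ$.
\end{proof}

\begin{theorem}[Existence of a surface]\label{the:surface}
Let $Y$ be a surface-like duality space. Then there exist a connected covering $Y' \to Y$, a closed oriented surface $S$ of genus $\ge 2$, and a map $\rho \colon Y' \to S$ satisfying:
\begin{enumerate}
\item\label{the:surface:ends} $Y'$ has exactly two ends, and their classes in $H_2(Y')$ are not zero;
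\item\label{the:surface:iso} $\rho$ induces isomorphisms on homology and cohomology with coefficients in any $\IQ[\pi_1(S)]$-module.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:essential} and~\ref{lem:lift} there is a finitely generated $J \subseteq \Lambda$ such that $Y_J$ has a full essential end. The classes of the ends of $Y_J$ add up to zero, so $Y_J$ has a second essential end. Let $T$ be its group. It is one-ended by Lemma~\ref{lem:full}~\eqref{lem:full:others}. By Lemma~\ref{lem:lift} the space $Y' = Y_T$ has a full essential end. Lemma~\ref{lem:full}~\eqref{lem:full:PD} applied to $T$ shows that $Y'$ has exactly two ends and that $H^2(T;\IQ T) \cong \IQ$. In particular assertion~\eqref{the:surface:ends} holds.

Bowditch~\cite[Theorem~0.1]{Bowditch} proved that a group $T$ of type $\mathrm{FP}_2$ over a field $k$ is virtually a closed surface group if $H^2(T;kT)$ has a one-dimensional invariant subspace. By Lemma~\ref{lem:FP} this applies here. Since $T$ is torsion free, it is then a $2$-dimensional Poincar\'e duality group over $\IZ$. Hence it is the fundamental group of a closed aspherical surface $S$, see~\cite{Eckmann}.

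Let $\rho \colon Y' \to S$ classify the $T$-covering $\widehat{Y} \to Y'$. Assertion~\eqref{the:surface:iso} is~\eqref{groupcoh}. The surface is orientable because $H_2(S) \cong H_2(Y') \neq 0$. Since $Y'$ has an essential end, a generator of $H_2(Y')$ maps to a non-zero multiple of $\alpha$. So the rank of the cup product form on $H^1(Y') \cong H^1(S)$ is at least that of the form on $H^1(Y)$. Hence the genus of $S$ is at least two.
\end{proof}

\section{Twisted signatures}

Let $S$ be a closed oriented surface of genus $g \ge 2$ with fundamental group $\pi$. A Fuchsian representation of $\pi$ lifts to $SL_2(\IR)$. This makes $E = \IR^2$ into a $\IQ\pi$-module with an invariant symplectic form. The associated flat bundle has Euler number $\pm(g-1)$, see~\cite{Milnor58}.

Let $N$ be a $2$-dimensional symmetric Poincar\'e complex of finitely generated projective $\IQ\pi$-modules. Then $H^1(N;E)$ carries a non-singular real symmetric form. Its signature $\sign_E(N)$ is additive and invariant under cobordism. By Meyer's theorem~\cite{Meyer}, the signature of a surface with coefficients in a flat symplectic plane bundle is, up to sign, four times the Euler number. So
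\begin{equation}\label{meyer}
\sign_E(S) = \pm 4(g-1) \neq 0.
\end{equation}

Over $\IQ\pi$ symmetric and quadratic $L$-theory agree. So the splitting in~\eqref{square} allows us to apply $\sign_E$ to $3$-dimensional symmetric Poincar\'e complexes in $\calc_{\IR}(\IQ\pi)$. We apply it to quadratic complexes over $\IZ\pi$ by symmetrizing and tensoring with $\IQ$.

Let $Y$ be as in Example~\ref{exa:duality} and let $(\rho,h) \colon Y \to S \times \IR$ be as in Section~\ref{sec:quinn}. Then $Y$ defines a symmetric Poincar\'e complex in $\calc_{\IR}(\IQ\pi)$, and hence an integer $\sign_E(Y)$. Let $\alpha_h \in H_2(Y;\IZ)$ be dual to the pullback under $h$ of the generator of $H^1_c(\IR;\IZ)$.

\begin{lemma}[Novikov's formula]\label{lem:novikov}
The symmetric form $(x,y) \mapsto \langle x \cup y,\alpha_h\rangle$ on $H^1(Y;\rho^*E)$ has finite rank, and its signature is $\sign_E(Y)$.
\end{lemma}

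\begin{proof}
Splitting writes the symmetric complex $C$ of $Y$, up to bounded homotopy equivalence, as a union $C^- \cup_N C^+$ of Poincar\'e pairs. Here $C^{\pm}$ lie over the two half-lines and $N$ is finitely generated projective. By definition $\sign_E(Y)$ is the signature of $H = H^1(N;E)$. The symmetric structure of $N$ is the Mayer-Vietoris boundary of that of $C$. So the form in the statement is the pullback of the form on $H$ under restriction.

Let $V^{\pm} \subseteq H$ be the image of $H^1(C^{\pm};E)$. By the Mayer-Vietoris sequence the image of $H^1(C;E)$ in $H$ is $V = V^- \cap V^+$. We have to show $\sign(V) = \sign(H)$.

Let $I^{\pm} \subseteq V^{\pm}$ be the image of the cohomology with compact supports $H^1_c(C^{\pm};E)$. Poincar\'e duality for $(C^{\pm},N)$ identifies $I^{\pm}$ with the kernel of $H_1(N;E) \to H_1(C^{\pm};E)$. This kernel is the annihilator of $V^{\pm}$. Hence $I^{\pm} = (V^{\pm})^{\perp}$. In particular $I^-$ and $I^+$ are isotropic, and $V^{\perp} = I^- + I^+$.

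The pullback of the form to $I^- \oplus I^+$ changes sign under $(x,y) \mapsto (x,-y)$. So $\sign(V^{\perp}) = 0$. Finally, $R = V \cap V^{\perp}$ is isotropic and $R^{\perp}/R$ is the orthogonal sum of $V/R$ and $V^{\perp}/R$. We conclude
\[
\sign(H) = \sign(R^{\perp}/R) = \sign(V) + \sign(V^{\perp}) = \sign(V). \qedhere
\]
\end{proof}

\begin{theorem}[Vanishing of the top component]\label{the:vanishing}
Let $Y'$ be a space as in Example~\ref{exa:duality}, and let $\rho \colon Y' \to S$ satisfy the conclusions of Theorem~\ref{the:surface}. Let $h \colon Y' \to \IR$ be a proper map, Lipschitz in the simplicial case, which sends the two ends to $-\infty$ and $+\infty$. Let $f \colon M \to Y'$ be a proper normal map of degree one. Suppose that $\sigma(f)$ is the assembly of $(\rho,h)_*\theta$ for some $\theta \in H_3^{\lf}(Y';\bfL)$.

Then $q(\theta) = 0$.
\end{theorem}

\begin{proof}
Rationally $\alpha_h$ is the class of one of the ends. Hence $\rho_*\alpha_h = d \cdot [S]$ for an integer $d \neq 0$, and the proper map $(\rho,h)$ has degree $\pm d$. The symmetrization of a surgery obstruction is the difference of the symmetric signatures of source and target, see~\cite{Ranicki80}. So
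\begin{equation}\label{difference}
\sign_E(\sigma(f)) = \sign_E(M) - \sign_E(Y').
\end{equation}
We compute the three terms.

The image of $(\rho,h)_*\theta$ in $H_2(S;\bfL) \cong H_2(S;L_0(\IZ)) \oplus L_2(\IZ) = \IZ \oplus \IZ/2$ has first component $\pm d \cdot q(\theta)$. Modulo torsion this group is generated by the product of the form $E_8 \in L_0(\IZ)$ with the symmetric $L$-theory fundamental class of $S$. This generator assembles to the product of $E_8$ with the symmetric signature of $S$. By~\eqref{square} we get
\[
\sign_E(\sigma(f)) = \pm 8 \cdot d \cdot q(\theta) \cdot \sign_E(S).
\]

The $3$-manifold $M$ is smoothable. After a bounded change of $h \circ f$ we can split $M$ along a closed surface which is a regular level set. This surface maps to $S$ with degree $d$. The oriented bordism group $\Omega_2(S)$ is $H_2(S;\IZ)$, so
\[
\sign_E(M) = d \cdot \sign_E(S).
\]

The map $\rho^* \colon H^1(S;E) \to H^1(Y';\rho^*E)$ is bijective. It identifies the form of Lemma~\ref{lem:novikov} with $d$ times the form of $S$. Hence
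\[
\sign_E(Y') = \frac{d}{|d|} \cdot \sign_E(S).
\]

Now~\eqref{meyer} and~\eqref{difference} give $8 \cdot |d| \cdot |q(\theta)| = |d| - 1$. Since $q(\theta)$ is an integer, it is zero.
\end{proof}

\section{Proof of Theorems~\ref{the:main},~\ref{the:stable} and~\ref{the:groups}}

\begin{proof}[Proof of Theorem~\ref{the:main}]
Choose a connected non-empty open subset $O \neq X$ whose inclusion is nullhomotopic. It is not compact. By Remark~\ref{rem:normal} it is orientable and is the target of a proper normal map of degree one.

Theorem~\ref{the:open} provides a surface-like open subset $Y \subseteq O$. Theorem~\ref{the:surface} provides a two-ended covering $Y' \to Y$ and a map $\rho \colon Y' \to S$. Choose a proper map $h \colon Y' \to \IR$ sending the ends to $\pm\infty$. Restrict the normal map to $Y$ and lift it to $f \colon M \to Y'$.

By Theorem~\ref{the:controlled} the class $\theta(f)$ satisfies the hypothesis of Theorem~\ref{the:vanishing}. So $q(\theta(f)) = 0$, that is, $\iota(Y') = 1$. The map $Y' \to X$ is a local homeomorphism. Hence $\iota(X) = 1$ by Theorem~\ref{the:quinn}~\eqref{the:quinn:local}.
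\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:stable}]
We can argue for each component separately.

\eqref{the:stable:mfd} Let $X$ be a $3$-dimensional ENR homology manifold. Daverman~\cite{Daverman81} proved that the product of $\IR^2$ with an ENR homology manifold of dimension $\ge 3$ has the DDP. We have $\iota(X \times \IR^2) = \iota(X) = 1$ by Theorem~\ref{the:main}. So $X \times \IR^2$ is a manifold by Theorem~\ref{the:quinn}~\eqref{the:quinn:mfd}. The claim about $X \times N$ follows, since being a manifold is a local property.

Conversely, if $X \times \IR^2$ is a $5$-manifold, then its retract $X$ is an ENR. The K\"unneth formula shows that $X$ has the local homology of $\IR^3$.

\eqref{the:stable:res} This follows from Theorem~\ref{the:main} and Theorem~\ref{the:quinn}~\eqref{the:quinn:product} and~\eqref{the:quinn:res}.

\eqref{the:stable:four} By assertion~\eqref{the:stable:mfd} the boundary of $W \times \IR^2$ is a manifold. If a connected ENR homology manifold of dimension $\ge 5$ has a non-empty manifold as boundary, then its interior has $\iota = 1$, see~\cite[Corollary~1.6]{BLW} or~\cite[Lemma~8.2]{FLW}. Now apply Theorem~\ref{the:quinn}~\eqref{the:quinn:product} and~\eqref{the:quinn:res} to the interior of $W$.
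\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:groups}]
By~\cite[Section~4 and Theorem~3.1]{FLW} there are a finite $3$-dimensional simplicial Poincar\'e complex $X$ modeling $BG$ and a normal map $f_0 \colon M_0 \to X$ of degree one. Since $G$ is a torsion free Farrell-Jones group, the surgery obstruction of $f_0$ is the assembly of a unique class $\theta_0$ in the $\bfL$-homology of $X$, twisted by the orientation homomorphism. By definition $s(BG) \in L_0(\IZ) = \IZ$ is the image of $\theta_0$ under the edge homomorphism, see~\cite[Subsection~5.1]{FLW}.

The covering of $X$ associated to the given subgroup is a surface-like duality space. Let $Y'$ and $\rho \colon Y' \to S$ be given by Theorem~\ref{the:surface}. Choose a finite subcomplex of $Y'$ which separates the two ends. The signed distance from it gives a proper Lipschitz map $h \colon Y' \to \IR$. Let $f$ be the lift of $f_0$ to $Y'$, and let $\theta \in H_3^{\lf}(Y';\bfL)$ be the lift of $\theta_0$. Then $q(\theta) = s(BG)$.

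Represent $\theta_0$ by a quadratic Poincar\'e cycle over $X$ in the sense of~\cite[\S 14 and Appendix~A]{RanickiBook}. Its assembly is cobordant over $\IZ G$ to the quadratic kernel of $f_0$. The cobordism is described by finitely many matrices over $\IZ G$. So its lift to $Y'$ is bounded for the simplicial metric, and hence bounded over $\IR$. After changing coefficients with $\rho$, it shows that $\sigma(f)$ is the assembly of $(\rho,h)_*\theta$. Theorem~\ref{the:vanishing} yields $s(BG) = 0$.

The rest is as in~\cite[Subsection~5.3]{FLW}. By~\cite[Theorem~5.13]{FLW} some normal map of degree one with target $X$ has trivial simple surgery obstruction. By the product formula the same holds for its product with $N$. This product has dimension $\ge 5$, so surgery in the category of $N$ turns it into a simple homotopy equivalence.
\end{proof}

\begin{example}[Infinite cyclic coverings]\label{exa:milnor}
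Let $G$ be a finitely presented $3$-dimensional Poincar\'e duality group which is a Farrell-Jones group, and let $G_0$ be an orientable subgroup of finite index. Let $H$ be the kernel of an epimorphism $G_0 \to \IZ$, and suppose $3 \le \dim H_1(H) < \infty$. Equivalently, the associated Alexander polynomial is non-zero and has degree at least three.

Since $\chi(G_0) = 0$, all rational homology groups of $H$ are finite-dimensional. The proof of Milnor's duality theorem~\cite{Milnor68} applies to Poincar\'e complexes. It shows that $H_2(H) \cong \IQ$ and that the cup product form on $H^1(H)$ is non-singular. So $H$ is surface-like, and Theorem~\ref{the:groups} applies to $G$.
\end{example}

\begin{remark}[The hypothesis of Theorem~\ref{the:groups}]
The proof of Theorem~\ref{the:open} uses duality on small open sets, which a finite Poincar\'e complex need not satisfy. This is why Theorem~\ref{the:groups} assumes the existence of a surface-like subgroup. We do not know how to remove this assumption.
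\end{remark}

\begin{thebibliography}{99}

\bibitem{Adams} J.~F. Adams, \emph{A new proof of a theorem of W.~H. Cockcroft}, J. London Math. Soc. \textbf{30} (1955), 482--488.

\bibitem{BLW} A.~Bartels, W.~L\"uck, and S.~Weinberger, \emph{On hyperbolic groups with spheres as boundary}, J. Differential Geom. \textbf{86} (2010), 1--16.

\bibitem{Bowditch} B.~H. Bowditch, \emph{Planar groups and the Seifert conjecture}, J. Reine Angew. Math. \textbf{576} (2004), 11--62.

\bibitem{Bredon} G.~E. Bredon, \emph{Sheaf theory}, second edition, Springer, 1997.

\bibitem{BFMW93} J.~Bryant, S.~Ferry, W.~Mio, and S.~Weinberger, \emph{Topology of homology manifolds}, Bull. Amer. Math. Soc. \textbf{28} (1993), 324--328.

\bibitem{BFMW96} J.~Bryant, S.~Ferry, W.~Mio, and S.~Weinberger, \emph{Topology of homology manifolds}, Ann. of Math. \textbf{143} (1996), 435--467; erratum, \textbf{200} (2024).

\bibitem{Cannon} J.~W. Cannon, \emph{The recognition problem: what is a topological manifold?}, Bull. Amer. Math. Soc. \textbf{84} (1978), 832--866.

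\bibitem{CRT} A.~Cavicchioli, D.~Repov\v{s}, and T.~L. Thickstun, \emph{Geometric topology of generalized $3$-manifolds}, Fundam. Prikl. Mat. \textbf{11} (2005), no.~4, 71--84.

\bibitem{Daverman81} R.~J. Daverman, \emph{Detecting the disjoint disks property}, Pacific J. Math. \textbf{93} (1981), 277--298.

\bibitem{DavermanBook} R.~J. Daverman, \emph{Decompositions of manifolds}, Academic Press, 1986.

\bibitem{DT} R.~J. Daverman and T.~L. Thickstun, \emph{The $3$-manifold recognition problem}, Trans. Amer. Math. Soc. \textbf{358} (2006), 5257--5270.

\bibitem{Eckmann} B.~Eckmann, \emph{Poincar\'e duality groups of dimension two are surface groups}, Combinatorial group theory and topology, Ann. of Math. Stud. \textbf{111}, 1987, 35--51.

\bibitem{FLW} S.~Ferry, W.~L\"uck, and S.~Weinberger, \emph{On the stable Cannon Conjecture}, J. Topol. \textbf{12} (2019), 799--832; arXiv:1804.00738.

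\bibitem{FP} S.~Ferry and E.~K. Pedersen, \emph{Epsilon surgery theory}, Novikov conjectures, index theorems and rigidity, Vol.~2, London Math. Soc. Lecture Note Ser. \textbf{227}, 1995, 167--226.

\bibitem{Gromov} M.~Gromov, \emph{Positive curvature, macroscopic dimension, spectral gaps and higher signatures}, Functional analysis on the eve of the 21st century, Vol.~II, Progr. Math. \textbf{132}, 1996, 1--213.

\bibitem{HLWW} F.~Hebestreit, M.~Land, M.~Weiss, and C.~Winges, \emph{Homology manifolds and euclidean bundles}, arXiv:2406.14677.

\bibitem{HR} F.~Hegenbarth and D.~Repov\v{s}, \emph{The Bryant-Ferry-Mio-Weinberger construction of generalized manifolds}, Geom. Topol. Monogr. \textbf{9} (2006), 17--32.

\bibitem{HS} J.~Howie and H.~R. Schneebeli, \emph{Homological and topological properties of locally indicable groups}, Manuscripta Math. \textbf{44} (1983), 71--93.

\bibitem{JL} A.~Jaikin-Zapirain and M.~Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. \textbf{201} (2025), 909--959.

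\bibitem{JLA} A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. \textbf{376} (2020), 1741--1793.

\bibitem{KK} M.~Kapovich and B.~Kleiner, \emph{Coarse Alexander duality and duality groups}, J. Differential Geom. \textbf{69} (2005), 279--352.

\bibitem{Meyer} W.~Meyer, \emph{Die Signatur von lokalen Koeffizientensystemen und Faserb\"undeln}, Bonner Math. Schriften \textbf{53} (1972).

\bibitem{Milnor58} J.~Milnor, \emph{On the existence of a connection with curvature zero}, Comment. Math. Helv. \textbf{32} (1958), 215--223.

\bibitem{Milnor68} J.~Milnor, \emph{Infinite cyclic coverings}, Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968, 115--133.

\bibitem{Novikov} S.~P. Novikov, \emph{Rational Pontrjagin classes. Homeomorphism and homotopy type of closed manifolds. I}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{29} (1965), 1373--1388.

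\bibitem{OpenAI} OpenAI, \emph{A modulus proof of Cannon's Conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem{Pardon} J.~Pardon, \emph{The Hilbert-Smith conjecture for three-manifolds}, J. Amer. Math. Soc. \textbf{26} (2013), 879--899.

\bibitem{PQR} E.~K. Pedersen, F.~Quinn, and A.~Ranicki, \emph{Controlled surgery with trivial local fundamental groups}, High-dimensional manifold topology, World Scientific, 2003, 421--426.

\bibitem{QuinnEnds} F.~Quinn, \emph{Ends of maps. III. Dimensions $4$ and $5$}, J. Differential Geom. \textbf{17} (1982), 503--521.

\bibitem{Quinn83} F.~Quinn, \emph{Resolutions of homology manifolds, and the topological characterization of manifolds}, Invent. Math. \textbf{72} (1983), 267--284; erratum, \textbf{85} (1986), 653.

\bibitem{Quinn87} F.~Quinn, \emph{An obstruction to the resolution of homology manifolds}, Michigan Math. J. \textbf{34} (1987), 285--291.

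\bibitem{QuinnProblems} F.~Quinn, \emph{Problems on homology manifolds}, Geom. Topol. Monogr. \textbf{9} (2006), 87--103.

\bibitem{Ranicki80} A.~Ranicki, \emph{The algebraic theory of surgery. II. Applications to topology}, Proc. London Math. Soc. \textbf{40} (1980), 193--283.

\bibitem{RanickiBook} A.~Ranicki, \emph{Algebraic $L$-theory and topological manifolds}, Cambridge Tracts in Math. \textbf{102}, 1992.

\bibitem{RanickiLower} A.~Ranicki, \emph{Lower $K$- and $L$-theory}, London Math. Soc. Lecture Note Ser. \textbf{178}, 1992.

\bibitem{Thickstun} T.~L. Thickstun, \emph{An extension of the loop theorem and resolutions of generalized $3$-manifolds with $0$-dimensional singular set}, Invent. Math. \textbf{78} (1984), 161--222.

\end{thebibliography}

\end{document}
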